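# Lengthening planks, and a short proof of the Kakeya set conjecture in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Wang–Zahl volume estimate for unions of $\delta$-tubes in $\mathbb R^3$, and hence of the three-dimensional Kakeya set conjecture. The sticky Kakeya theorem is not assumed. Apart from textbook facts, the only input is a planar incidence theorem of Orponen and Shmerkin.

## 1. Introduction

A compact subset of $\mathbb R^n$ is called a Kakeya set if every direction is represented by a unit segment inside it. Davies [Dav71] showed that such sets have full dimension in the plane. We give a new proof of the following theorem of Wang and Zahl [WZ25].

**Theorem 1.1.** *If $E\subset\mathbb R^3$ is a Kakeya set, then its Hausdorff and Minkowski dimensions equal 3.*

We obtain it from their volume estimate. A $\delta$-tube is the $\delta$-neighbourhood of a unit segment. For a set $\mathbb T$ of $\delta$-tubes, let $m(\mathbb T)$ be the least $m$ such that each convex set $W$ contains at most $m|W|/|T|$ of them.

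**Theorem 1.2.** *Given $\varepsilon>0$, there are $K$ and $\delta_0>0$ with the following property. Let $\delta\le\delta_0$, and let $\mathbb T$ be a non-empty set of at most $\delta^{-5}$ $\delta$-tubes in the unit ball of $\mathbb R^3$. Let $Y(T)\subset T$ be measurable sets with $\sum|Y(T)|\ge\lambda\sum|T|$, where $\lambda>0$. Then*
$$\Big|\bigcup_{T\in\mathbb T}Y(T)\Big|\ \ge\ \delta^{\varepsilon}\lambda^{K}\,m(\mathbb T)^{-1}\sum_{T\in\mathbb T}|T|.$$

This contains Theorem 1.2 and Corollary 1.10 of [WZ25]. The bound on $\#\mathbb T$ is automatic in both. The Wolff axioms, and in particular $\delta$-separation of directions, give $m(\mathbb T)=O(1)$.

### 1.1. Proof philosophy, and previous work

The original proof follows a program of Katz and Tao [Tao14] and has two parts. The sticky case is treated in [WZ22, WZ24], and the general case is reduced to it in [WZ25]. Guth, Wang and Zahl [GWZ26] streamlined the reduction, keeping the sticky theorem as an input. Both reductions use a self-improving induction between two volume estimates, together with factoring lemmas for convex sets.

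The argument below replaces both parts. It needs no extremal families, self-improving volume estimate, convex factoring, random rigid motions, multilinear Kakeya inequality or polynomial partitioning. It also avoids the maximal estimate of [PYZ22]. Its one substantial input, Theorem 5.1, already underlies the earlier proofs by way of [OSW24].

Much of the geometry is borrowed.

- Planiness and graininess, and the mechanism behind Lemma 6.2, come from Katz, Łaba and Tao [KLT00].
- The slope function $f$, the twisted projection $z-f(t)y$, and the plan of combining a Beck-type theorem with Kaufman's argument [Kau68] come from [WZ22].
- Lemma 5.2 is a variant of a theorem of Orponen, Shmerkin and Wang [OSW24], and it follows their bootstrapping strategy.
- Lemmas 7.1 and 7.2 are versions of the $L^2$ arguments for transverse planks and hairbrushes in [WZ25, GWZ26], which go back to [Cor77, Wol95]. Those papers also rescale planks anisotropically.
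- Lipschitz branching functions appear in [KS19, OS23], and submodular ones in several variables appear in [CPZ24]. Zooming in at a typical scale is in the spirit of [HS12].

The steps that appear to be new are the use of a point of differentiability in place of an extremal family, the scale invariance in Corollary 7.3, the continuity argument of Section 8, and the elementary treatment of affine $f$ in Lemma 6.3.

Recent manuscripts of OpenAI announce the Kakeya maximal conjecture in $\mathbb R^3$ [Op26a] and local smoothing in all dimensions [Op26b]. We do not use these results, and we have not compared our argument with their proofs.

## 2. A sketch of the proof

Write lines as $x=u+tv$, with $x\in\mathbb R^2$. Thicken the tubes to radius $a$, sort them by direction into $\rho$-caps, and let $d(a,\rho)$ be the sum over the caps of the volume of the union. On a logarithmic scale $d$ is Lipschitz. If Theorem 1.2 fails, there is a point of differentiability $(a_0,\rho_0)$ at which $d$ is too small and both partial derivatives are non-zero. Near this point,
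$$d(a,\rho)\approx d_0\,(a/a_0)^A(\rho/\rho_0)^{-B},\qquad A,B>0.$$
Here $A>0$ says that the union does not fill balls, and $B>0$ says that the lines cross at every angle near $\rho_0$. We will cover half of the configuration by $a_0\times\rho_0\times1$ planks of total volume roughly $d_0$. This contradicts the definition of $m(\mathbb T)$.

We first cover segments of length $c$ by $a_0\times\rho_0c\times c$ planks. This is trivial when $c=a_0/\rho_0$. Doubling $c$ costs a constant factor, so the task is to stop these factors from accumulating. We show that a moderately wasteful cover can always be replaced by an efficient one.

Córdoba's argument shrinks wasteful planks to efficient planks of a different shape. Since $A,B>0$, efficiency survives when the cross-section is dilated (Section 7). Thus the lines in an efficient plank form a self-similar configuration after rescaling. Self-similar configurations lie in very flat planks (Section 6), and from these we recover efficient planks of the original shape (Section 8).

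## 3. Notation

### 3.1. Scales and counting

We argue by contradiction, so all objects depend on an index $n\to\infty$. *Fixed* numbers, and the constants in $O(\cdot)$ and $\lesssim$, do not depend on $n$. There is a large parameter $R\to\infty$. We write $X\lessapprox Y$ for $X\le R^{o(1)}Y$, and $X\approx Y$ if also $Y\lessapprox X$. A number is *tiny* if it is eventually less than $R^{-k}$ for each fixed $k$. All scales, including $R$, are rounded to powers of 2.

Let $\Omega$ be a finite set with $\log\#\Omega=O((\log R)^2)$. A *refinement* is a subset of size $\approx\#\Omega$. To *refine* is to replace $\Omega$ by a refinement, possibly along a subsequence. A *variable* is a function on $\Omega$. We put
$$[X]=\#X(\Omega),\qquad [X\mid Y]=[X,Y]/[Y].$$
If $X$ is real or vector valued, then $X_a$ denotes $X$ rounded down to the grid of spacing $a$.

We call $X$ *regular* if each fibre has $\lessapprox\#\Omega/[X]$ elements. A regular variable stays regular after refining, and its count is unchanged up to $\approx$. Hence estimates for such counts may be checked on a refinement.

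Any $\sqrt{\log R}$ variables can be made regular at once by pigeonholing their dyadic fibre sizes. This costs $(1+\log_2\#\Omega)^{\sqrt{\log R}}\approx1$. We can also treat a family $X_a$ at all scales $a=a_*R^{O(1)}$. To do so, regularize at $a_*R^s$ for $s\in J^{-1}\mathbb Z\cap[-J,J]$, where $J=\lfloor\log\log R\rfloor$. Intermediate scales are within a factor $\approx1$ of these.

**Convention.** Whenever variables or such families are introduced, we refine so that they, and all tuples of them that we use, are regular. When a count is prescribed in a hypothesis, regularity is part of the hypothesis.

If $X$ is regular, then $\log[X]$ is within $o(\log R)$ of its Shannon entropy for the uniform measure on $\Omega$. Counts therefore obey the usual entropy inequalities. In particular,
$$[X\mid Y,Z]\lessapprox[X\mid Y],\qquad [U]\lessapprox[U\mid X]\,[U\mid Y]\,\frac{[X][Y]}{[X,Y]},\tag{3.1}$$
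and the same holds with every count conditioned on a further variable.

We say $Y$ *determines* $X$ if $[X\mid Y]\approx1$. This holds if $X$ takes $\lessapprox1$ values on each fibre of $Y$. Two variables are *equivalent* if each determines the other. We say $X$ and $Y$ are *independent given* $Z$ if $[X\mid Y,Z]\approx[X\mid Z]$.

**Lemma 3.1.** *Let $\mathcal X$ be a family of $\lessapprox1$ variables. Suppose that $Y$ and the pairs $(X,Y)$, $X\in\mathcal X$, are uniformly regular. Call a fibre of $Y$ good if every $X\in\mathcal X$ is regular on it and takes $\approx[X\mid Y]$ values there. Then, for a suitable choice of the implicit factors, the good fibres contain half of $\Omega$.*

*Proof.* Let $C\approx1$ be the regularity constant. Discard the fibres of size less than $\#\Omega/(4[Y])$, and those on which some $X$ takes more than $4C\,\#\mathcal X\,[X\mid Y]$ values. Each operation removes at most a quarter of $\Omega$. On a remaining fibre $F$, each value of $X$ is taken at most $4C\,\#F/[X\mid Y]$ times. ∎

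An estimate proved for an arbitrary sequence of good fibres holds for all of them uniformly, since we may apply it to the worst one. The union of the resulting refinements of the fibres is then a refinement of $\Omega$.

### 3.2. Configurations and planks

Let $\mathbb L$ be a finite indexed family of lines $\ell\colon x=u+tv$, with $u,v\in\mathbb R^2$ of size $O(1)$. A *configuration* with time step $\delta$ over a dyadic interval $I\subset[0,1)$ is a set
$$\Omega\subset\mathbb L\times(\delta\mathbb Z\cap I),\qquad\#\Omega\approx\#\mathbb L\cdot|I|/\delta.$$
Unless stated otherwise, $I=[0,1)$. We regard $\ell,t,u,v$ and $x=u+tv$ as variables, and write
$$\langle X\rangle=[X\mid t],\qquad\langle X\mid Y\rangle=[X\mid Y,t],\qquad d(a,\rho)=a^2\langle x_a,v_\rho\rangle.$$
If $\delta\le c\le|I|$ and $Z$ is a function of $(\ell,t_c)$, then
$$[t\mid Z,t_c]\approx c/\delta,\tag{3.2}$$
because $[t\mid Z,t_c]\gtrapprox[t\mid\ell,t_c]=\#\Omega/[\ell,t_c]\gtrapprox c/\delta$.

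For $a\le b$, an $a\times b\times c$ *plank* is a set $\{(x,t):t\in I',\ x-u_0-tv_0\in P\}$. Here $P$ is a closed $a\times b$ rectangle and $I'$ is a dyadic interval of length $c$. The plank *covers* $(\ell,t)$ if $t\in I'$ and it contains the whole segment of $\ell$ over $I'$. The *volume* of a cover is the sum of the volumes of its planks.

An $O(a)\times O(b)\times c$ plank in a cover can be replaced by $O(1)$ planks of dimensions $a\times b\times c$, by subdividing its two end faces.

## 4. A Córdoba-type $L^2$ argument

The next lemma says that a union of thin strips in the plane consists of thicker strips, which are nearly disjoint and nearly filled.

**Lemma 4.1.** *Let $a$ and $\gamma\le c$ be scales. Let $Z$ be a variable, and let $s,\alpha,m$ be real variables with $|m|=O(a/\gamma)$. Put*
$$w=\alpha+m(s-s_c),\qquad L^b=(s_c,\alpha_b,m_{b/c}).$$
*Suppose $[s_\gamma\mid Z,L^a]\approx c/\gamma$. Then, after refining, there is $b\in[a,ac/\gamma]$ with*
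$$[Z,s_\gamma,w_a]\gtrapprox\frac c\gamma\,\frac ba\,[Z,L^b].\tag{4.1}$$
*Consequently $(Z,s_\gamma,w_a)$ determines $L^b$, and $[s_\gamma,w_a\mid Z,L^b]\approx(c/\gamma)(b/a)$.*

*Proof.* Call the values of $(Z,L^a)$ *strips*, and the values of $(Z,s_\gamma,w_a)$ *pixels*. A strip and a pixel are incident if they occur together on $\Omega$. Let $M$ be the number of strips. Two strips with the same $(Z,s_c)$ have distance $\Delta=|\alpha-\alpha'|+c|m-m'|$, computed from the rounded values. Other pairs are infinitely far apart.

At a common pixel of two strips we have
$$|\alpha-\alpha'+(m-m')(s_\gamma-s_c)|=O(a).$$
Hence they share $O\big(\frac c\gamma\frac a{a+\Delta}\big)$ pixels, and they share none unless $\Delta\le Cac/\gamma$, for a constant $C$.

Let $N_b(S)$ be the number of strips within distance $Cb$ of $S$. Choose a dyadic $b(S)\in[a,ac/\gamma]$ maximizing $N_b(S)/b$. Refine so that $b(S)=b$ and $N\le N_b(S)<2N$ for all remaining strips. Then $[Z,L^b]=O(M/N)$.

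Summing over dyadic distances and using maximality, we find that each remaining strip has $\lessapprox N(c/\gamma)(a/b)$ shared pixels, counted with multiplicity. By regularity there are still $\approx Mc/\gamma$ incidences. Cauchy–Schwarz gives
$$[Z,s_\gamma,w_a]\gtrapprox\frac{(Mc/\gamma)^2}{MN(c/\gamma)(a/b)}=\frac MN\,\frac c\gamma\,\frac ba,$$
which proves (4.1). The last assertions follow because each value of $(Z,L^b)$ occurs with only $O((c/\gamma)(b/a))$ pixels. ∎

Taking $s=t$ and using (3.2), we obtain the following.

**Corollary 4.2.** *In a configuration, let $Z,\alpha,m$ be functions of $(\ell,t_c)$, with $|m|=O(a/\delta)$. Let $w=\alpha+m(t-t_c)$. Then, after refining, there is $b\ge a$ with*
$$\langle m_{b/c}\mid Z,w_a\rangle\approx1,\qquad\langle w_a\mid Z,w_b\rangle\approx b/a.$$

We may replace $Z$ by any variable that is equivalent to it given $t$. If $(Z,t)$ determines $w_{b_0}$ for some $b_0\ge a$, then the second formula forces $b\lessapprox b_0$, and we may take $b\le b_0$.

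## 5. The chords of a graph

A non-empty set $\mathcal P$ of dyadic $\mu$-squares is a $(\mu,\alpha,C)$-*set* if each dyadic $\nu$-square, $\mu\le\nu\le1$, contains at most $C\nu^\alpha\#\mathcal P$ of them. A *dyadic $\mu$-tube* is the union of the lines whose slope and intercept lie in a given dyadic $\mu$-square of $[-1,1)\times\mathbb R$. We identify the tube with this square. The following is [OS23, Theorem 1.3], with $t=1$.

**Theorem 5.1** (Orponen–Shmerkin)**.** *For $\alpha\in(0,1)$ there is $\epsilon>0$ such that the following holds for all sufficiently small dyadic $\mu$. Let $\mathcal P$ be a $(\mu,1,\mu^{-\epsilon})$-set of squares in $[0,1)^2$, and let $\mathcal T$ be a set of dyadic $\mu$-tubes. Suppose that each $P\in\mathcal P$ meets every tube of some $(\mu,\alpha,\mu^{-\epsilon})$-set $\mathcal T(P)\subset\mathcal T$. Then $\#\mathcal T\ge\mu^{-2\alpha-\epsilon}$.*

We use it once, to show that a graph is either nearly straight or has chords of all slopes.

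**Lemma 5.2.** *Let $\delta$ be tiny, with $\log(1/\delta)=O((\log R)^2)$. Let $S\subset\delta\mathbb Z\cap[0,1)$ and $F\colon S\to[0,1)$. Let $G\subset S\times S$ be symmetric, with $\#G\approx\delta^{-2}$. Then, along a subsequence, one of the following holds.*

*(A) For some fixed $\epsilon>0$, $F$ is within $R^{-\epsilon}$ of an affine function on $\approx\delta^{-1}$ points of $S$.*

*(B) On a refinement of $G$, the slope $\sigma=\frac{F(t')-F(t)}{t'-t}$ satisfies $[\sigma_{1/R}\mid t]\approx R$, and $|t-t'|\approx1$.*

*Proof.* **Step 1.** Refine $G$ so that $|t-t'|\approx1$. After dividing $F$ by a number $\approx1$, we may assume $|\sigma|<1$. Pass to a subsequence along which
$$\varphi(s)=\lim\frac{\log[\sigma_{R^{-s}}\mid t]}{\log R},\qquad\varphi'(s)=\lim\frac{\log[\sigma_{R^{-s}}\mid t']}{\log R}$$
exist for all $s>0$. Put $\alpha=\inf\varphi(s)/s$ and $\alpha'=\inf\varphi'(s)/s$. Since the original $G$ was symmetric, we may assume $\alpha'\le\alpha\le1$. If $\alpha=1$, then (B) holds.

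**Step 2.** Suppose $0<\alpha<1$. Fix $s>0$, and put $\mu=R^{-s}$ and $M=[\sigma_\mu\mid t]\gtrapprox\mu^{-\alpha}$. Let $L$ be the dyadic $\mu$-tube associated to the line through $(t,F(t))$ and $(t',F(t'))$. Given either $t$ or $t'$, it is equivalent to $\sigma_\mu$. Since $t$ and $t'$ are independent, (3.1) gives
$$[L]\lessapprox M\,[\sigma_\mu\mid t'].\tag{5.1}$$

Apply Lemma 3.1 with $Y=t$. In a good fibre, keep the tubes that occur at least half as often as the average tube. There are $\approx M$ of these. Each $\nu$-interval of slopes, $\mu\le\nu\le1$, contains $\lessapprox\nu^\alpha M$ of them, because $\sigma_\nu$ is regular on the fibre and takes $\gtrapprox\nu^{-\alpha}$ values. There are $\approx\delta^{-1}$ good fibres, so we may select $\approx\mu^{-1}$ of them with $\mu$-separated times. The squares containing the corresponding points $(t,F(t))$ form a $(\mu,1,R^{o(1)})$-set.

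Now retain each value of $L$ independently with probability $\min(1,\mu^{-\alpha}/M)$. By the Chernoff and Markov inequalities, there is an outcome with the following properties:

- $\lessapprox[L]\mu^{-\alpha}/M$ tubes are retained.
- Each selected point keeps $\approx\mu^{-\alpha}$ tubes.
- Of these, $\lessapprox(\nu/\mu)^\alpha$ lie in any $\nu$-interval of slopes.

Theorem 5.1 gives $[L]\gtrapprox M\mu^{-\alpha-\epsilon}$, with $\epsilon=\epsilon(\alpha)$. By (5.1), $\varphi'(s)\ge(\alpha+\epsilon)s$. This holds for every $s$, which contradicts $\alpha'\le\alpha$.

**Step 3.** Suppose $\alpha=\alpha'=0$. By Cauchy–Schwarz there are $\approx\delta^{-3}$ triples with $(t,t'),(t,t'')\in G$. Regular variables of either pair keep their counts on this set. Refine it so that $|\sigma(t,t')-\sigma(t,t'')|+R^{-1}$ is comparable to a single number $\gamma$.

If $\gamma\approx1$, the two chords cross transversally at $(t,F(t))$. Then $t'$, $t''$ and the two slopes at precision $\mu=R^{-s}$ determine $t_\mu$. Thus
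$$\mu^{-1}\approx[t_\mu\mid t',t'']\lessapprox[\sigma_\mu\mid t']^2.$$
This gives $\alpha'\ge1/2$, which is false. Hence $\gamma\le R^{-2\epsilon}$ along a subsequence, for some fixed $\epsilon>0$. Fixing the most popular pair $(t,t'')$ gives (A). ∎

## 6. Self-similar configurations lie in flat planks

Fix $A,B>0$. A configuration is *self-similar* if its time step is tiny and
$$\langle x_a,v_\rho\rangle\approx a^{A-2}\rho^{-B}\qquad\text{whenever }R^{-O(1)}\le a\le\rho\le1.\tag{6.1}$$
The goal of this section is the following result.

**Proposition 6.1.** *For each fixed integer $k\ge1$ there are scales $a\le\rho\le1$ of size $R^{-O(1)}$, with $a/\rho=R^{-k}$, such that the following holds. Every self-similar configuration has a refinement with a cover by $a\times\rho\times1$ planks of volume $\lessapprox R^2a^A\rho^{-B}$.*

Throughout the section, $\lambda=R^{-k-3}$ and $\tau=R^{-1}$. We write $x=(y,z)$ and $v=(p,q)$.

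### 6.1. Finding grains

**Lemma 6.2.** *Let $\Omega$ be self-similar. After refining, and possibly exchanging $y$ and $z$, there is a function $f$ of $(t,u_\lambda,v_\lambda)$ with $|f|\le1$ and*
$$\langle(z-fy)_{\lambda^2}\mid u_\lambda,v_\lambda\rangle\lessapprox\lambda^{A-1}.$$

*Proof.* **Step 1.** Put $Q=(t_\lambda,x_\lambda)$, $\xi=(t_{\lambda^2},x_{\lambda^2})$ and $V=v_\lambda$. The variable $(t_a,x_a,v_\rho)$ is equivalent to a function of $(\ell,t_a)$, so by (3.2) its count is $\approx a^{-1}\langle x_a,v_\rho\rangle$. Hence
$$[V\mid\xi]\approx[V\mid Q]\approx\lambda^{-B},\qquad[\xi\mid Q,V]\approx\lambda^{A-3}.$$
Project along $V$, by setting
$$\pi=\pi_V(\xi)=\big(x_{\lambda^2}-(t_{\lambda^2}-t_\lambda)V\big)_{\lambda^2}.$$
This is within $O(\lambda^2)$ of the position of $\ell$ at time $t_\lambda$. So (3.2) gives $[t_{\lambda^2}\mid Q,V,\pi]\approx\lambda^{-1}$, and therefore $[\pi\mid Q,V]\approx\lambda^{A-2}$.

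**Step 2.** We select a second direction. By Lemma 3.1 we may refine so that every $Q$ occurs with $\lessapprox\lambda^{-B}$ values of $V$, and every $(Q,V)$ occurs with $\lessapprox\lambda^{A-2}$ values of $\pi$. By the same lemma, for half of the elements of $\Omega$ the value of $\xi$ occurs with $\gtrapprox\lambda^{-B}$ values of $V$.

For each $Q$, choose $V'=V'(Q)$ uniformly at random from the values of $V$ that occur with $Q$. The expected number of elements whose $\xi$ occurs with $V'(Q)$ is $\approx\#\Omega$. Fix a choice attaining the expectation, and refine to these elements. Then $\pi'=\pi_{V'}(\xi)$ satisfies $[\pi'\mid Q]\lessapprox\lambda^{A-2}$.

Refine so that $|V-V'|+\lambda$ is comparable to a single scale $\nu\le1$. Then $Q$ determines $v_\nu$. But $[v_\nu\mid Q]\approx\nu^{-B}$, so $|V-V'|\approx1$. After refining and exchanging coordinates if necessary, $V-V'$ is parallel to $(1,f)$ with $|f|\le1$.

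**Step 3.** The linear form $z-fy$ takes the same value $h$ on $V$ and $V'$. Put $\zeta=(z-fy-h(t-t_\lambda))_{\lambda^2}$. Given $(Q,V)$, each of $\pi$ and $\pi'$ determines $\zeta$, and together they determine $\xi$. By (3.1),
$$[\zeta\mid Q,V]\lessapprox\frac{[\pi\mid Q,V]\,[\pi'\mid Q,V]}{[\xi\mid Q,V]}\lessapprox\lambda^{A-1}.$$
Finally, $x_\lambda$ takes $O(1)$ values for each $(t,u_\lambda,v_\lambda)$, and we keep the most popular one. Then $Q,V,f,h$ are functions of $(t,u_\lambda,v_\lambda)$, and the lemma follows. ∎

### 6.2. The grains do not twist

**Lemma 6.3.** *Let $\Omega$ be a self-similar configuration over an interval $I$ of length $\tau$. Let $f$ be a function of $t$ with $|f|\le1$, and put $w=z-fy$. Suppose that $\langle w_\lambda\rangle\lessapprox\lambda^{A-1}$. Then, after refining, the segments over $[0,1)$ of the lines occurring in $\Omega$ are covered by $\lessapprox(R^2\lambda)^{A-1}$ planks of dimensions $R^3\lambda\times1\times1$.*

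*Proof.* **Step 1.** Given $t$, the variables $x_a$ and $(y_a,w_a)$ are equivalent. So (6.1) gives $\langle y_\lambda\mid w_\lambda\rangle\gtrapprox\lambda^{-1}$, which is the largest possible value. It follows that
$$\langle y_\mu\mid w_\nu\rangle\approx\mu^{-1},\qquad\langle w_\mu\rangle\approx\mu^{A-1}\qquad(\lambda\le\mu,\nu\le1).\tag{6.2}$$
For $\lambda\le a\le1$ we also have
$$\langle w_\lambda\mid w_a,y_\lambda,v_a\rangle\gtrapprox\frac{\langle x_\lambda,v_a\rangle}{(a/\lambda)\langle x_a,v_a\rangle}\approx(a/\lambda)^{1-A}\approx\langle w_\lambda\mid w_a\rangle.\tag{6.3}$$

**Step 2.** Pass to a subsequence along which $\log[f_{R^{-s}}]/\log R$ converges for all $s\ge0$. Let $s$ be the largest zero of the limit in $[0,k+1]$, and put $\psi=R^{-s}\ge R^2\lambda$. Refine so that $f_\psi$ is a constant $f_0$.

Replace $z,q,f$ by $z-f_0y$, $q-f_0p$, $f-f_0$. This leaves $w$ unchanged and preserves (6.1). Now $0\le f<\psi$, so $w=z+O(\psi)$.

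Apply Corollary 4.2 to $z$, with slope $q$, length $\tau$ and thickness $\psi$. It gives $b\in[\psi,1]$ with $\langle w_\psi\mid w_b\rangle\approx b/\psi$. Since $A>0$, (6.2) forces $b\approx\psi$. Therefore
$$\langle q_{R\psi}\mid w_\psi\rangle\approx1.\tag{6.4}$$
Given $t$, the pair $(w_\psi,q_{R\psi})$ is equivalent to $(z(t_\tau)_\psi,q_{R\psi})$. The latter is a function of $\ell$, so it takes $\approx\psi^{A-1}$ values by (3.2), (6.2) and (6.4). The lines with a given value lie in an $O(R\psi)\times O(1)\times1$ plank. If $s=k+1$, we are done.

We now assume $s<k+1$ and derive a contradiction. By the choice of $s$,
$$f\text{ is not within }R^{-\epsilon}\psi\text{ of a constant on any refinement, for any fixed }\epsilon>0.\tag{6.5}$$

**Step 3.** By Cauchy–Schwarz there is a symmetric set $G$ of $\approx(\tau/\delta)^2$ pairs of times, each pair shared by $\approx\#\mathbb L$ lines. For any such $G$, or any refinement of it, put
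$$\Omega_G=\{(\ell,t,t'):(t,t')\in G,\ (\ell,t)\in\Omega,\ (\ell,t')\in\Omega\}.$$
This set has density $\approx1$ in a product, so $\ell,t,t'$ are jointly independent. Regular variables on $G$, or on $\Omega$ at either time, stay regular on $\Omega_G$ with the same counts. Unless another time is shown, variables are evaluated at $t$.

Rescale $I$ to $[0,1)$ and apply Lemma 5.2 to $F=f/\psi$, on the set of times occurring in $G$. Put $a=\tau\psi$.

**Step 4.** Suppose that (B) holds, and work on the corresponding set $\Omega_G$. Then $|t'-t|\approx\tau$, and the slope $\sigma=\frac{f(t')-f(t)}{t'-t}$ satisfies $|\sigma|\lessapprox R\psi$ and $[\sigma_\psi\mid t]\approx R$. Put $h=q-\sigma y$ and $Z=(t,w_a)$. We compute
$$w(t')=w+(t'-t)\big(h-f(t')p\big)=w+(t'-t)h+O(a).$$
By (6.4), $(Z,t')$ determines $w(t')_\psi$. Moreover $(Z,t',w(t')_a)$ determines $h_\psi$. Using (6.2) at time $t'$, we obtain
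$$[h_\psi\mid Z,t']\lessapprox(\psi/a)^{1-A}=R^{1-A}.\tag{6.6}$$

On the other hand, $(\sigma,h)$ lies on a line of slope $-y$. Apply Lemma 4.1 with abscissa $\sigma$, step $\psi$, length $R\psi$, thickness $\psi$, slope $-y$ and intercept $q-\sigma_{R\psi}y$. Its hypothesis holds because $\sigma_{R\psi}$ takes $\approx1$ values and $[\sigma_\psi\mid\ell,t]\approx R$. By (4.1) and (6.2), for some $b\in[\psi,R\psi]$,
$$[Z,\sigma_\psi,h_\psi]\gtrapprox R\,\frac b\psi\,[Z,y_{b/(R\psi)}]\approx R^2[Z].$$
Thus $[h_\psi\mid Z,\sigma_\psi]\gtrapprox R$.

Now $t'$ is independent of $\ell$ given $(t,\sigma_\psi)$, while $(\ell,t,\sigma_\psi)$ determines $Z$ and $h_\psi$. Hence $[h_\psi\mid Z,t']\gtrapprox R$. This contradicts (6.6).

**Step 5.** Suppose that (A) holds. After refining $\Omega$, there are an affine function $\bar f$ of slope $\sigma$, and a scale $\mu=R^{-\epsilon}$ with fixed $\epsilon\in(0,1/2]$, such that $|f-\bar f|\le\mu^2\psi$. Since $0\le f<\psi$, we have $|\sigma|\lessapprox R\psi$. By (6.5), in fact $|\sigma|\approx R\psi$.

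Along each line, $g=z-\bar f(t)y$ is a quadratic polynomial in $t$, with
$$g'=q-\sigma y-\bar f(t)p,\qquad g''=-2\sigma p.\tag{6.7}$$
Given $(t,y_\tau)$, the difference $g-w=(f-\bar f)y$ is known to within $\mu^2a$. So, given $(t,y_\tau)$, the variables $g_b$ and $w_b$ are equivalent for $b\ge\mu^2a$. Note that $\mu^2a\ge\lambda$.

On a time interval of length $\mu\tau$, the function $g$ differs from its tangent line at the left endpoint by $\lessapprox\mu^2a$, and $g'$ varies by $\lessapprox\mu\psi$. Apply Corollary 4.2 to this tangent line, with $Z=y_\tau$, length $\mu\tau$ and thickness $\mu^2a$. As in Step 2, (6.2) forces $b\approx\mu^2a$. Hence $(t,y_\tau,w_\lambda)$ determines $g'_{\mu\psi}$.

By (6.7), $(t,y_\lambda,v_a)$ also determines $g'_{\mu\psi}$, because $a\le\mu\psi$ and $|\sigma|\lambda\lessapprox\mu\psi$. By (6.3), $w_\lambda$ and $(y_\lambda,v_a)$ are independent given $(t,y_\tau,w_a)$. So (3.1) shows that
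$$(t,y_\tau,g_a)\ \text{ determines }\ g'_{\mu\psi}.\tag{6.8}$$

Form $\Omega_G$ again from the current $\Omega$, with $|t'-t|\approx\tau$. Then $(t,t',x_\lambda)$ determines each of the following in turn.

1. $g'(t)_{\mu\psi}$, by (6.8).
2. $y(t')_\tau$ and $g(t')_a$, by Taylor's formula, since $|g''|\tau^2\lessapprox a$.
3. $g'(t')_{\mu\psi}$, by (6.8) at time $t'$.
4. $p_\mu$, since $g'(t')-g'(t)=-2\sigma(t'-t)p$ and $|\sigma(t'-t)|\approx\psi$.
5. $q_\mu$, by (6.7).

Since $t'$ is independent of $(\ell,t)$, we conclude that $\langle v_\mu\mid x_\lambda\rangle\approx1$. By (6.1) this count is $\approx\mu^{-B}$, which is a contradiction. ∎

### 6.3. Proof of Proposition 6.1

Apply Lemma 6.2, and then apply Lemma 3.1 with $Y=(u_\lambda,v_\lambda,t_\tau)$. By (3.2) and (6.1) there are $\approx R\lambda^{A-2-B}$ fibres. On each good fibre, rescale by $x\mapsto(x-u_\lambda-tv_\lambda)/\lambda$.

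The result is a configuration over an interval of length $\tau$, by (3.2). It is self-similar, since its counts are $\approx\langle x_{\lambda a},v_{\lambda\rho}\rangle/\langle x_\lambda,v_\lambda\rangle$. On the fibre, $f$ is a function of $t$, and Lemma 6.2 supplies the remaining hypothesis of Lemma 6.3.

Apply Lemma 6.3 and undo the rescaling. With $a=R^3\lambda^2$ and $\rho=\lambda$, a refinement of $\Omega$ is covered by $a\times\rho\times1$ planks of total volume
$$\lessapprox R\lambda^{A-2-B}\cdot(R^2\lambda)^{A-1}\cdot R^3\lambda^3=R^{2A+2}\lambda^{2A-B}\le R^2a^A\rho^{-B}.\qquad∎$$

## 7. Planiness and graininess propagate between scales

In Sections 7 and 8, $\Omega$ is a configuration, and $a_0,\rho_0$ are scales such that $\delta/a_0$, $a_0/\rho_0$ and $\rho_0$ are tiny. A thickness $a=a_0R^{O(1)}$, or an angle $\rho=\rho_0R^{O(1)}$, is called *admissible*. We assume that for some number $d_0$ and some fixed $A,B>0$,
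$$d(a,\rho)\approx d_0(a/a_0)^A(\rho/\rho_0)^{-B}\qquad\text{for all admissible }a,\rho.\tag{7.1}$$
This has two consequences, in which $a$ and $\rho$ are admissible.

**(Thin)** *Suppose that $(U,t)$ determines $v_\rho$ and confines $x$ to an $O(a')\times O(b)$ rectangle, where $a\le a'\le b$. If $\langle x_a\mid U\rangle\gtrapprox a'b/a^2$, then $a'\approx a$.*

Indeed, with $a''=\min(a',Ra)$,
$$\langle x_a\mid U\rangle\lessapprox\langle x_{a''}\mid U\rangle\,\langle x_a\mid x_{a''},v_\rho\rangle\lessapprox\frac{a'b}{(a'')^2}\Big(\frac{a''}a\Big)^{2-A}.$$

**(Broad)** *If $\rho'\le\rho$ and $\langle v_{\rho'}\mid x_a,v_\rho\rangle\approx1$, then $\rho'\approx\rho$.*

This follows from (7.1) at the angle $\max(\rho',\rho/R)$.

Let $c\in[a_0/\rho_0,1]$ be a length, and put $\theta_0=a_0/(\rho_0c)$. A ratio $\theta\le1$ is *admissible* if $\theta=\theta_0R^{O(1)}$. A $\theta$-*field* is a function $e$ of $(\ell,t_c)$ with values in a maximal $\theta$-separated subset of the unit circle. We now write $(y,z)$ and $(p,q)$ for the coordinates of $x$ and $v$ in the frame $(e,e^\perp)$, and we put
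$$G_a=(e,\ y_{a/\theta},\ z_a),\qquad D_\rho=(e,\ p_\rho,\ q_{\theta\rho}).$$
These are rectangles parallel to $e$, with side ratio $\theta$, that contain $x$ and $v$ respectively.

If $a=\theta\rho c$ and $b=\rho c$, then given $t$ the pair $(G_a,D_\rho)$ is equivalent to
$$W=\big(t_c,\ y(t_c)_b,\ z(t_c)_a,\ D_\rho\big),\tag{7.2}$$
which is a function of $(\ell,t_c)$. Each fibre of $W$ is covered by $O(1)$ planks of dimensions $a\times b\times c$. By (3.2), $[W]\approx c^{-1}\langle G_a,D_\rho\rangle$. So a field gives a cover of volume $\lessapprox ab\langle G_a,D_\rho\rangle$.

Conversely, take a cover of volume $\mathcal V$ by $a\times b\times c$ planks. Assign a plank to each $(\ell,t_c)$, and round the long direction of its cross-section. This gives a field with $ab\langle G_a,D_\rho\rangle\lessapprox\mathcal V$.

Let $\theta$ be admissible. We call a $\theta$-field *grainy at* an admissible thickness $a$ if
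$$\langle x_a\mid G_a,v_{\rho_1}\rangle\approx\theta^{-1}\quad\text{for some admissible }\rho_1.$$
The same then holds for every larger $\rho_1$.

**Lemma 7.1.** *If $e$ is grainy at $a$, then $\langle D_\rho\mid x_a,v_\rho\rangle\approx1$ for all admissible $\rho\ge a/(\theta c)$.*

*Proof.* Put $b=a/\theta$. We may assume $\rho_1\ge\rho$.

**Step 1.** We show that $e$ is determined. After refining and exchanging the axes of $\mathbb R^2$ if necessary, $e$ has slope $m\in[-1,1]$. Apply Lemma 4.1 to the line through $x$ with slope $m$. We take $Z=(t,v_{\rho_1})$, let $s,w$ be the standard coordinates of $x$, and use step $a$, length $b$ and thickness $a$.

Here $L^a$ is equivalent to $G_a$, so the hypothesis of that lemma is graininess. We obtain $a'\in[a,b]$ such that $(Z,x_a)$ determines $m_{a'/b}$ and
$$\langle x_a\mid v_{\rho_1},L^{a'}\rangle\approx a'b/a^2.$$
By (Thin), $a'\approx a$. Thus $(t,x_a,v_{\rho_1})$ determines $e$.

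**Step 2.** Put $c'=b/\rho\le c$. Given $t$, the variable $Z=(e,x_b,v_\rho)$ is equivalent to a function of $(\ell,t_{c'})$. Corollary 4.2, applied to $z$ with length $c'$, gives $a'\in[a,b]$ with
$$\langle q_{a'/c'}\mid Z,z_a\rangle\approx1,\qquad\langle z_a\mid Z,z_{a'}\rangle\approx a'/a.$$
Put $U=(e,x_b,v_{\rho_1},z_{a'})$. Then $(U,z_a)$ is equivalent to $(G_a,v_{\rho_1})$, so
$$\langle x_a\mid U\rangle\approx\langle z_a\mid U\rangle\,\langle x_a\mid U,z_a\rangle\gtrapprox\frac{a'}a\cdot\frac ba.$$
By (Thin), $a'\approx a$, and so $a'/c'\approx\theta\rho$. Hence $(t,e,x_a,v_\rho)$ determines $D_\rho$. Together with Step 1, this proves the lemma. ∎

**Lemma 7.2.** *Suppose $\langle D_\rho\mid x_{a_1},v_\rho\rangle\approx1$, with $a_1$ and $\rho$ admissible. Then $\langle x_a\mid G_a,D_\rho\rangle\approx\theta^{-1}$ for all admissible $a\le\theta\rho c$. In particular, $e$ is grainy at each such $a$.*

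*Proof.* We may decrease $a_1$ so that $a_1\le a$. Put $b=a/\theta$ and $c'=b/\rho\le c$. Given $t$, the variable $Z=(G_a,D_\rho)$ is equivalent to a function of $(\ell,t_{c'})$. Corollary 4.2, applied to $y$ with length $c'$, gives $b'\in[a,b]$ with
$$\langle p_{b'/c'}\mid Z,y_a\rangle\approx1,\qquad\langle y_a\mid Z,y_{b'}\rangle\approx b'/a.$$
Now $(t,x_{a_1},v_\rho)$ determines $(Z,y_a)$, and hence $p_{b'/c'}$. Since $b'/c'\ge\theta\rho$, it also determines $q_{b'/c'}$, and thus $v_{b'/c'}$. By (Broad), $b'/c'\approx\rho$, which means $b'\approx b$. ∎

The two lemmas feed each other, and this makes graininess independent of the scale.

**Corollary 7.3.** *If $e$ is grainy at one admissible thickness, then*
$$\langle G_a,D_\rho\rangle\approx\theta\,\langle x_a,v_\rho\rangle\qquad\text{for all admissible }a,\rho\text{ with }a\le\theta\rho c.\tag{7.3}$$

*Proof.* Suppose $e$ is grainy at $a_1$. Lemmas 7.1 and 7.2, at the admissible angle $\max(a,a_1)/(\theta c)$, show that $e$ is grainy at $a$. Applying them again at the angle $\rho$, we obtain
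$$\langle x_a,v_\rho\rangle\approx\langle x_a,G_a,D_\rho\rangle\approx\theta^{-1}\langle G_a,D_\rho\rangle.$$
The variables in (7.3) are regular, and the argument applies along every subsequence. So (7.3) holds without the refinements made in its proof. ∎

Finally, we show how to obtain a grainy field from a cover.

**Lemma 7.4.** *Suppose $\Omega$ has a cover by $a\times b\times c$ planks of volume $\mathcal V\le R^{O(1)}d_0$, where $a$ and $b/c$ are admissible. Then, after refining, there is an admissible $\rho'\in[a/c,b/c]$ such that*

*(i) $d(a,\rho')\lessapprox\mathcal V$;*

*(ii) for each admissible $\theta'\ge a/(\rho'c)$ there is a $\theta'$-field that is grainy at $a$.*

*Proof.* Let $e$ be the $(a/b)$-field given by the cover, and put $Z=(G_a,D_{b/c})$. Corollary 4.2, applied to $y$ with length $c$, gives $b'\in[a,b]$ as in the proof of Lemma 7.2. Put $\rho'=b'/c$. Then $(t,Z,x_a)$ determines $v_{\rho'}$, so
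$$d(a,\rho')\lessapprox a^2\langle Z,x_a\rangle\lessapprox ab\langle Z\rangle\lessapprox\mathcal V.$$
Since $d(a,\cdot)$ is non-increasing and $B>0$, (7.1) shows that $\rho'$ is admissible.

For (ii), note that $a\le a/\theta'\le b'$. Thus $\langle y_a\mid Z,y_{b'}\rangle\approx b'/a$ implies $\langle y_a\mid Z,y_{a/\theta'}\rangle\approx1/\theta'$. Round $e$ to a $\theta'$-field $e'$, with associated rectangles $G'_a$. Then $(Z,y_{a/\theta'})$ determines $(G'_a,v_{b/c})$. Hence $\langle x_a\mid G'_a,v_{b/c}\rangle\approx1/\theta'$. ∎

## 8. Lengthening the planks

We keep the assumption (7.1). A $c$-*cover* is a cover by $a_0\times\rho_0c\times c$ planks.

### 8.1. Wasteful covers can be improved

**Proposition 8.1.** *Let $c\in[a_0/\rho_0,1]$. If a refinement of $\Omega$ has a $c$-cover of volume at most $Rd_0$, then a further refinement has a $c$-cover of volume $\lessapprox d_0$.*

*Proof.* **Step 1.** By Lemma 7.4 and Corollary 7.3, there are an admissible $\theta$ and a $\theta$-field satisfying (7.3). Put $b=\rho_0c$ and $a=\theta b$, and let $W$ be as in (7.2). On each good fibre of $W$, use the coordinates
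$$\tilde t=\frac{t-t_c}c,\qquad\tilde x=\Big(\frac{y-y(t_c)_b-(t-t_c)p_{\rho_0}}b,\ \frac{z-z(t_c)_a-(t-t_c)q_{\theta\rho_0}}a\Big).$$
The lines have bounded parameters in these coordinates. By (3.2) and Lemma 3.1, the fibre becomes a configuration, whose time step $\delta/c$ is tiny.

Given $(t,W)$, the pair $(\tilde x_\mu,\tilde v_\nu)$ is equivalent to $(G_{\mu a},D_{\nu\rho_0})$. For $R^{-O(1)}\le\mu\le\nu\le1$, (7.3) and (7.1) give
$$\langle\tilde x_\mu,\tilde v_\nu\mid W\rangle\approx\frac{\langle G_{\mu a},D_{\nu\rho_0}\rangle}{\langle G_a,D_{\rho_0}\rangle}\approx\mu^{A-2}\nu^{-B}.$$
So the good fibres are self-similar.

**Step 2.** Fix an integer $k\ge1$ so large that $R^{2/A+2/B+1-k}\theta\le\theta_0$. Let $\mu\le\nu$ be the scales from Proposition 6.1, so that $\mu/\nu=R^{-k}$. Apply that proposition to each good fibre, and undo the rescaling.

Each $\mu\times\nu$ cross-section is mapped by a linear map with singular values $a\le b$. Its image lies in an $a'\times b'$ rectangle of comparable area, where
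$$\mu a\lesssim a'\lesssim\nu a,\qquad\mu b\lesssim b'\lesssim\nu b.$$
After pigeonholing $a'$ and $b'$, a refinement of $\Omega$ has a cover by $a'\times b'\times c$ planks. By (7.3) and (7.1), its volume is
$$\mathcal V\lessapprox[W]\,abc\cdot R^2\mu^A\nu^{-B}\approx R^2\,d(\mu a,\nu\rho_0).$$

**Step 3.** Apply Lemma 7.4 to this cover. It gives $\rho'\lesssim\nu\rho_0$ with $d(a',\rho')\lessapprox\mathcal V$. By (7.1), this says
$$\Big(\frac{a'}{\mu a}\Big)^A\Big(\frac{\nu\rho_0}{\rho'}\Big)^B\lessapprox R^2.$$
Both factors are $\gtrsim1$, so each is $\lessapprox R^2$. Therefore
$$\frac{a'}{\rho'c}\lessapprox R^{2/A+2/B}\,\frac\mu\nu\,\theta\le R^{-1}\theta_0.$$
By part (ii) of Lemma 7.4, there is a $\theta_0$-field that is grainy at $a'$. By Corollary 7.3, it satisfies (7.3) at $(a_0,\rho_0)$. The associated $c$-cover has volume
$$\lessapprox a_0\rho_0c\cdot\theta_0\langle x_{a_0},v_{\rho_0}\rangle\approx d_0.\qquad∎$$

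### 8.2. From short planks to long planks

**Proposition 8.2.** *For all large $n$, some subset containing half of $\Omega$ has a cover by $a_0\times\rho_0\times1$ planks of volume at most $Rd_0$.*

*Proof.* Put $N=\log_2(1/\delta)$, so that $N\lessapprox1$. We claim that the following holds for all large $n$, uniformly over dyadic $c\in[a_0/\rho_0,1]$.

> If $\Omega'\subset\Omega$ has at least $N^{-2}\#\Omega$ elements and has a $c$-cover of volume at most $Rd_0$, then some $a_0\times\rho_0c\times c$ plank $P$ covers at least $|P|R^{-1/2}d_0^{-1}\#\Omega$ elements of $\Omega'$.

Otherwise there is a sequence of counterexamples $(c,\Omega')$. This is a refinement of $\Omega$, so Proposition 8.1 and the pigeonhole principle give a contradiction.

When $c=a_0/\rho_0$ we have $\theta_0=1$, and a constant field gives a $c$-cover of $\Omega$ of volume $\lessapprox d_0$.

Now suppose that $c<1$, and that $\Omega_c\subset\Omega$ has a $c$-cover of volume at most $Rd_0$. Use the claim repeatedly, each time removing the elements covered by the plank it provides. Stop when fewer than $N^{-2}\#\Omega$ elements remain. Let $\Omega_{2c}$ be the set of removed elements. The planks used have total volume at most $R^{1/2}d_0$.

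Segments in one of these planks extend, over the parent time interval, to segments in a $3a_0\times3\rho_0c\times2c$ plank. So $\Omega_{2c}$ has a $2c$-cover of volume $O(R^{1/2}d_0)\le Rd_0$. We reach $c=1$ after at most $N$ steps, having lost at most $N^{-1}\#\Omega$ elements. ∎

## 9. From planks to the Kakeya set conjecture

*Proof of Theorem 1.2.* **Step 1.** Suppose the theorem fails for some $\varepsilon$. For each $n$, take a counterexample with $K=n$ and $\delta\le1/n$. Write $U=\bigcup Y(T)$ and $m=m(\mathbb T)$. Since $|U|\gtrsim\lambda\delta^2$ and $m^{-1}\sum|T|\lesssim1$, we have $\lambda^{n-1}\gtrsim\delta^2$. Thus $\lambda=\delta^{o(1)}$.

Round $\delta$ to a power of 2, and for the moment take $R=1/\delta$. After a rigid motion, and keeping a constant fraction of $\sum|Y(T)|$, we may assume that the axes have the form $x=u+tv$ with $|v|\le1$, and that the shadings lie over $0\le t<1$.

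Let $\Omega$ consist of the pairs $(T,t)$, with $t\in\delta\mathbb Z\cap[0,1)$, for which the part of $Y(T)$ over $[t,t+\delta)$ has measure at least $\kappa\lambda\delta^3$. Here $\kappa$ is a small constant, and we identify $T$ with its axis. Then $\#\Omega\gtrsim\lambda\,\#\mathbb T/\delta$, so $\Omega$ is a configuration. For each element of $\Omega$, the set $U$ has measure $\gtrsim\lambda\delta^3$ within distance $O(\delta)$ of $(x,t)$. Hence $d(\delta,1)\lessapprox|U|$.

Let $\delta\le a\le b$. The tubes whose axes over $[0,1)$ lie in a given $a\times b\times1$ plank are contained in a convex set of volume $O(ab)$. There are therefore $O(mab/\delta^2)$ of them. So every cover of a refinement of $\Omega$ by such planks has volume
$$\mathcal V\ \ge\ \delta^{o(1)}m^{-1}\sum|T|\ \ge\ \delta^{-\varepsilon+o(1)}\,d(\delta,1).\tag{9.1}$$

**Step 2.** Make the variables $(t,x_a,v_\rho)$ regular for $\delta\le a,\rho\le1$. By the Arzelà–Ascoli argument, along a subsequence the limit
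$$\Phi(s,r)=\lim\frac{\log d(\delta^s,\delta^r)}{\log(1/\delta)}$$
exists uniformly on $[0,1]^2$. The function $\Phi$ is Lipschitz, non-increasing in $s$, and non-decreasing in $r$. By (3.1),
$$\Phi(s',r)-\Phi(s,r)\le\Phi(s',0)-\Phi(s,0)\qquad(s\le s').\tag{9.2}$$

Put $\Lambda=\Phi(1,0)+\varepsilon$. The values of $(u_a,v_a)$ give a cover by $a\times a\times1$ planks of volume $\lessapprox d(a,a)$. So (9.1) gives $\Phi(s,s)\ge\Lambda$ for all $s$.

In particular, $\Phi(0,0)\ge\Lambda>\Phi(1,0)$. Hence there is a set of $s\in(0,1)$ of positive measure on which $\Phi(s,0)<\Lambda$ and $\partial_s\Phi(s,0)<0$. By the theorems of Rademacher and Fubini, this set contains a point $s_0$ such that $\Phi$ is differentiable at $(s_0,r)$ for almost every $r$.

Since $\Phi(s_0,0)<\Lambda\le\Phi(s_0,s_0)$, there is a point of differentiability $(s_0,r_0)$ with $0<r_0<s_0$ and
$$\Phi(s_0,r_0)<\Lambda,\qquad B:=\partial_r\Phi(s_0,r_0)>0.$$
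By (9.2), we also have $A:=-\partial_s\Phi(s_0,r_0)>0$.

**Step 3.** We now change $R$. Choose $\eta\to0$, with $\eta\ge1/\log(1/\delta)$, so slowly that all of the following errors are at most $\delta^{-\eta}$: the loss in the density of $\Omega$, the regularity constants from Step 2, and the multiplicative error in the convergence to $\Phi$. Put
$$R=\delta^{-\sqrt\eta},\qquad a_0=\delta^{s_0},\qquad\rho_0=\delta^{r_0},\qquad d_0=\delta^{-\Phi(s_0,r_0)}.$$
Then $\delta^{-\eta}=R^{o(1)}$, and $\log\#\Omega=O(\log(1/\delta))=O((\log R)^2)$. So $\Omega$ is still a configuration, and the variables from Step 2 are still regular. Since $R=\delta^{-o(1)}$ and $0<r_0<s_0<1$, the numbers $\delta/a_0$, $a_0/\rho_0$ and $\rho_0$ are tiny.

Admissible scales correspond to points $(s,r)$ within $O(\sqrt\eta)$ of $(s_0,r_0)$. At such points,
$$\Phi(s,r)=\Phi(s_0,r_0)-A(s-s_0)+B(r-r_0)+o(\sqrt\eta).$$
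This gives (7.1). By Proposition 8.2, half of $\Omega$ has a cover by $a_0\times\rho_0\times1$ planks of volume at most $Rd_0=\delta^{-\Phi(s_0,r_0)-o(1)}$. By (9.1), this volume is at least $\delta^{-\Lambda+o(1)}$. This contradicts $\Phi(s_0,r_0)<\Lambda$. ∎

*Proof of Theorem 1.1.* Cover $E$ by balls, with $N_j$ balls of radius $2^{-j}$ for each $j\ge j_0$, where $j_0$ is large. Every unit segment in $E$ has length at least $j^{-2}$ inside the balls of radius $2^{-j}$, for some $j$. Hence there is a single $j$ that works for a set of directions of outer measure $\gtrsim j^{-2}$.

Put $\delta=2^{-j}$, and select $\gtrsim j^{-2}\delta^{-2}$ of the corresponding segments, with $\delta$-separated directions. Since $E$ is bounded, a fixed fraction of their $\delta$-neighbourhoods lie in one unit ball. Shade these tubes by the doubled balls of radius $2\delta$. Theorem 1.2 gives $N_j\delta^3\gtrsim\delta^\varepsilon j^{-2K-2}$, and so
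$$\sum_jN_j2^{-j(3-2\varepsilon)}\gtrsim1.$$
As $\varepsilon>0$ is arbitrary, $E$ has Hausdorff dimension 3. Its lower Minkowski dimension is at least as large. ∎
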